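\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\def\cL{\mathcal L}
\def\cK{\mathcal K}
\def\cP{\mathcal P}
\def\cQ{\mathcal Q}
\def\cG{\mathcal G}
\def\cE{\mathcal E}
\def\cN{\mathcal N}
\def\cO{\mathcal O}
\def\cV{\mathcal V}
\def\fD{\mathfrak D}
\def\bX{\mathbf X}
\def\bE{\mathbf E}
\def\mR{\mathbf R}
\def\disk{\mathbb D}
\def\Diff{\mathrm{Diff}}
\def\id{\mathrm{id}}
\def\cc{\mathrm{c.c.}}
\def\ep{\varepsilon}
\def\pa{\partial}
\def\pt{\partial_t}
\def\cn{\!\cdot\!\nabla}
\def\nm{\mathsf n}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\av}[1]{\langle #1\rangle}
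\newcommand{\en}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title[No slow manifold in any planar container]{The low-Mach-number Euler equations have no slow manifold in any planar container}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Compressible Euler equations; rotating shallow water equations; low Mach number; solid wall; slow manifold; resonance.}
\subjclass[2020]{35Q31 (Primary) 35B25, 76N15, 76U60 (Secondary)}

\begin{abstract}
We prove that sound cannot be exactly eliminated from a slightly compressible flow in a closed planar container, whatever its shape. In every smooth bounded planar domain, the compressible Euler equations and the rotating shallow water equations have no invariant slow manifold of class $C^2$ through the state of rest. Quantitatively, at Mach number $\ep$ every balance relation with bounded derivatives violates the equations by at least $e^{-C/\ep}$. The obstruction is a vortex carrying two trapped vorticity waves whose beat is tuned to an eigenfrequency of the container. If the wall and the pressure law are analytic, the bound is sharp up to the constant in the exponent: accuracy $e^{-c/\ep}$ is attained for data of finite Sobolev regularity. As a consequence, the Mach number expansion of the slow manifold diverges at an exactly factorial rate.
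\end{abstract}
\maketitle

\section{Introduction}
A slightly compressible fluid in a closed vessel carries slow vortices and fast sound waves. This paper determines how completely the waves can be eliminated. The density $\rho$ and the velocity $u$ obey
\[
\pt\rho+\dv(\rho u)=0,\qquad \pt u+u\cn u+\frac{\nabla p(\rho)}{\ep^2\rho}+\frac f\ep\,u^\perp=0,\qquad u\cdot\nm\big|_{\pa\Omega}=0 .
\]
Here $\ep$ is the Mach number, $p$ is smooth with $p'(1)=1$, and $\nm$ is the outward normal. The domain $\Omega$ is a smooth, bounded, connected domain or a flat torus, of dimension two or three. In dimension two, $u^\perp=(-u_2,u_1)$ and $f$ is any real constant. In dimension three, $f=0$. The case $f=0$ is the barotropic Euler system, and the case $f\neq0$, $p=\rho^2/2$ is the rotating shallow water system.

Take $\ep u$ as the new velocity and $t/\ep$ as the new time, and put $\sigma=\log\rho$. The unknown $W=(\sigma,u)$ then solves
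\begin{equation}\label{Euler}
\pt W=F(W):=-u\cn W-\cL\big(W+N(W)\big),\qquad u\cdot\nm\big|_{\pa\Omega}=0,
\end{equation}
where
\[
\cL W=(\dv u,\ \nabla\sigma+fu^\perp),\qquad N(W)=\Big(\int_0^\sigma\big(p'(e^s)-1\big)\,ds,\ 0\Big).
\]
The parameter has disappeared. Flows at Mach number $\ep$ are now solutions of size $\ep$, observed for times of order $1/\ep$.

Write $\|\cdot\|_l$ for the norm of $H^l=H^l(\Omega)$, and $\bX^l$ for the set of $W\in H^l$ with $u\cdot\nm=0$. Let $\cP$ be the $L^2$ projection onto the kernel of $\cL$ under this boundary condition, and let $\cQ=1-\cP$. The slow space $\bE^l=\cP H^l$ consists of the incompressible states if $f=0$ and of the geostrophic states if $f\ne0$. An integer $m\ge3$ is fixed throughout.

A \emph{balance relation} expresses the fast part of the state through the slow part. It is a $C^1$ map
\[
\Phi:\{z\in\bE^m:\|z\|_m<\ep\}\to\cQ\bX^m,\qquad\text{and we write}\quad B(z)=z+\Phi(z).
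\]
Its graph is an \emph{invariant slow manifold} if each point $B(z)$ is the initial value of a solution in $C([0,t_0];\bX^m)$, for some $t_0>0$, that stays on the graph. The failure of invariance is measured by the \emph{defect}
\begin{equation}\label{defect}
\fD(z)=F(B(z))-DB(z)\,\cP F(B(z))\in\cQ H^{m-1},\qquad z\in\bE^{m+1}.
\end{equation}
This is the velocity at which a solution leaves the graph (Lemma \ref{lem:defect}).

\begin{theorem}\label{thm:main}
Consider the system \eqref{Euler}.
\begin{itemize}
\item[(a)] \emph{(Nonexistence.)} Let $\Omega$ be two-dimensional, $\alpha\in(\frac12,1]$ and $M\ge1$. There are $\ep_0,C>0$ such that, for $\ep\le\ep_0$, every balance relation with
\begin{equation}\label{class}
\|\Phi(z)\|_m\le M\ep,\quad\|D\Phi(z)\|\le M,\quad\|D\Phi(z)-D\Phi(z')\|\le M\|z-z'\|_m^\alpha
\end{equation}
satisfies
\[
\sup_{\|z\|_{m+1}<\ep}\|\fD(z)\|_{m-1}\ge e^{-C/\ep}.
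\]
In particular, no invariant slow manifold of class $C^{1,\alpha}$, however small, passes through the state of rest.
\item[(b)] \emph{(Sharpness.)} Let $\Omega$ have dimension two or three, and let $p$ and $\pa\Omega$ be real analytic. There are $\ep_0,c,C>0$ such that, for each $\ep\le\ep_0$, some real analytic balance relation satisfies $\|D^j\Phi\|\le C\ep^{2-j}$ for $j=0,1,2$ and
\[
\|\fD(z)\|_{m-1}\le e^{-c/\ep}\qquad\text{for all }z\in\bE^{m+1}\text{ with }\|z\|_m<\ep .
\]
\item[(c)] \emph{(Divergence.)} Let $\Omega$ be two-dimensional, and let $p$ and $\pa\Omega$ be real analytic. The equation $\fD=0$ has a unique formal solution $\sum_{n\ge2}\Phi^{(n)}$ in bounded homogeneous polynomials $\Phi^{(n)}:\bE^m\to\cQ\bX^m$ of degree $n$, and
\[
0<\limsup_{n\to\infty}\big(\|\Phi^{(n)}\|/n!\big)^{1/n}<\infty .
\]
For $z$ in a dense $G_\delta$ subset of $\bE^m$, the series $\sum\ep^n\Phi^{(n)}(z)$ diverges in $H^m$ for every $\ep\ne0$.
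\end{itemize}
\end{theorem}
\begin{proof}
Part (a) is proved in Section \ref{sec:non}, from the construction in Section \ref{sec:vortex}. Part (b) is contained in Theorem \ref{thm:exp}, which also gives an exponentially small error for solutions on times of order $1/\ep$. Part (c) is Corollary \ref{cor:div}.
\end{proof}

The incompressible limit for prepared data goes back to Ebin \cite{Ebin} and Klainerman and Majda \cite{KM}; for solid walls see Schochet \cite{Sch}. Our starting point is the work of Cheng \cite{Cheng,Cheng2} on general data in a bounded domain. It shows that the linear splitting $\cP+\cQ$ decouples the slow motion from the fast one up to a relative error $O(\ep)$. Nonlinear corrections of the splitting suppress the waves to any finite order. This is the content of the bounded derivative method \cite{BK} and of normal mode initialization \cite{BT}. Leith \cite{Leith} and Lorenz \cite{Lorenz} introduced the slow manifold as the ideal limit of such corrections, and raised the question of its existence.

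The answer has long been expected to be negative \cite{LK,Warn}; see the reviews of MacKay \cite{MacKay} and Vanneste \cite{Van}. The evidence comes from low-order models, from matched asymptotics for radiation to infinity in the manner of Lighthill \cite{Light,FMN}, and from exponential asymptotics for special solutions of the Boussinesq equations \cite{VY}. We know of no earlier proof for \eqref{Euler} in a bounded or periodic domain. On the positive side, exponentially accurate slow manifolds are known for analytic systems whose slow vector field is bounded. This is due to Neishtadt in finite dimensions; see Kristiansen and Wulff \cite{KW} for the history and for semilinear fast equations. Transport is an unbounded slow vector field. For the periodic primitive equations, Temam and Wirosoetisno \cite{TW,TW2} handle it by Galerkin truncation. Their method needs Gevrey solutions and gives a fractional power of $1/\ep$ in the exponent.

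The difficulty in (a) is that a closed container offers no radiation to infinity, no symmetry, and only a discrete set of acoustic frequencies, all far above those of the flow. We place in $\Omega$ a steady vortex of size $1/k$, where $k\sim1/\ep$. It traps two vorticity waves of angular wavenumber $k$ on two nearby circles that rotate at different speeds. Their product is axisymmetric and oscillates at a frequency of order one, which we tune to an eigenfrequency of the container. The resonant forcing is exponentially small. It can nevertheless be computed, because to leading order it is the integral of a function of one sign. By taking the circles close together we make it dominate the errors caused by the shape of the wall. That short vorticity waves can be Doppler shifted into resonance with fast waves is familiar from linear instability theory \cite{Ford}; see also \cite{VY2}.

For (b) we use the iteration with Cauchy estimates described in \cite{MacKay,KW}, but in Lagrangian variables. There the slow vector field is bounded, as Ebin and Marsden \cite{EM} found for incompressible flow. It is also holomorphic, which is the mechanism behind the analyticity of particle paths \cite{Serfati,GST}. This is why the data need no analyticity.

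Part (a) leaves open three-dimensional containers, exponents $\alpha\le\frac12$, and balance relations that lose derivatives. By (c), no derivative is lost at any order of the expansion.

Section \ref{sec:ell} collects the elliptic theory. Section \ref{sec:vortex} builds the resonance, and Section \ref{sec:non} derives the lower bound from it. Section \ref{sec:exp} proves the upper bound, and Section \ref{sec:div} combines the two bounds.

We use the usual product and composition estimates in Sobolev spaces without comment. We also use the following facts from \cite{EM,BB}. The $H^m$ diffeomorphisms of $\overline\Omega$ form a topological group $\Diff$, which acts continuously on $H^l$ for $l\le m$. The flow $X_t$ of a vector field in $C_tH^m$ tangent to $\pa\Omega$ is a $C^1$ curve in $\Diff$. Along it, $W\circ X_t$ is $C^1$ in $H^l$ if $W\in H^{l+1}$ and $l\le m$. Spaces are complexified when needed, and $(\cdot,\cdot)$ is the $L^2$ product.

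\section{Elliptic Estimates and the Defect}\label{sec:ell}
Define the vorticity operator $\cK W=\curl u-f\sigma$, so that $\cK\cL=0$. The div-curl estimate (see \cite{BB}) gives, for $l\ge1$,
\begin{equation}\label{ell}
\|W\|_l\le C\big(\|\cL W\|_{l-1}+\|\cK W\|_{l-1}+\|u\cdot\nm\|_{H^{l-1/2}(\pa\Omega)}+\|W\|_0\big),
\end{equation}
and $W\in H^l$ whenever the right side is finite. The operator $\cL$ is skew-adjoint on $L^2$ with domain $\{\sigma\in H^1,\ \dv u\in L^2,\ u\cdot\nm=0\}$. Hence the range of $\cQ$ is the closure of the range of $\cL$, and $\cK\cQ=0$. Also $\cP\cL=0$ on $\bX^1$.

\begin{proposition}\label{prop:ell}
The spectrum of $\cL$ is a discrete, symmetric, unbounded subset of $i\mR$. Its nonzero points are eigenvalues of finite multiplicity with smooth eigenfunctions. Let $l\ge1$.
\begin{itemize}
\item[(i)] The resolvent of $\cL$ and the projection $\cP$ are bounded from $H^l$ to $\bX^l$, and
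\begin{equation}\label{Pest}
\|\cP W\|_l\le C\big(\|\cK W\|_{l-1}+\|W\|_0\big).
\end{equation}
\item[(ii)] If $\lambda=0$ or $\lambda$ is outside the spectrum, then $\lambda-\cL:\cQ\bX^l\to\cQ H^{l-1}$ is an isomorphism.
\end{itemize}
\end{proposition}
\begin{proof}
On the range of $\cQ$ we have $\cK=0$. By \eqref{ell}, the restriction of $\cL$ to this range has compact resolvent. It is also injective, real and skew-adjoint. This gives the spectral statements, and (ii) follows by induction on $l$ from \eqref{ell}. If $(\lambda-\cL)W=W'$, then $\lambda\cK W=\cK W'$, and the same induction bounds the resolvent on $H^l$. Finally, \eqref{Pest} is \eqref{ell} applied to $\cP W$.
\end{proof}

The expression $\cK(u\cn\tilde W)-u\cn\cK\tilde W$ is bilinear in $\nabla u$ and $\nabla\tilde W$. Since $\cK\tilde W=\cK\cP\tilde W$, estimate \eqref{Pest} yields
\begin{equation}\label{bil}
\|\cP(u\cn\tilde W)\|_m\le C\|u\|_m\big(\|\tilde W\|_m+\|\cP\tilde W\|_{m+1}\big).
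\end{equation}
We have $\cP F(W)=-\cP(u\cn W)$ on $\bX^m$. Thus $\cP F(B(z))\in\bE^m$ for $z\in\bE^{m+1}$, and \eqref{defect} is well defined.

\begin{lemma}\label{lem:defect}
Let $W\in C([0,t_0];\bX^m)$ solve \eqref{Euler} with $W(0)=B(z)$ and $z\in\bE^{m+1}$. Then $W-B(\cP W)$ has derivative $\fD(z)$ in $H^{m-1}$ at $t=0$. In particular, an invariant slow manifold has zero defect.
\end{lemma}
\begin{proof}
The function $g=\cK W-\cK z$ vanishes at $t=0$. By the vorticity equation, $(\pt+u\cn)g=g_1$ with $g_1\in C([0,t_0];H^{m-1})$. Integration along the flow shows that $g(t)/t\to g_1(0)$ in $H^{m-1}$. By \eqref{Pest}, $\cP W$ is differentiable in $H^m$ at $t=0$, and the chain rule applies.
\end{proof}

\section{A Vortex in Resonance with the Container}\label{sec:vortex}
In this section and the next, $\Omega$ is two-dimensional. Fix an eigenvalue $i\omega_0$ of $\cL$ with $\omega_0>|f|$. Let $\cN$ be its eigenspace and let $\kappa=(\omega_0^2-f^2)^{1/2}$. A nonzero element of $\cN$ has $\sigma\not\equiv0$, since otherwise $fu^\perp=i\omega_0u$. Place the origin at an interior point such that $W\mapsto\sigma(0)$ does not vanish on $\cN$.

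We use polar coordinates $(r,\varphi)$, write $u=ve_r+we_\varphi$, and set $\disk_j=\{r<j\varrho\}$. Here $\varrho$ is so small that $\overline{\disk}_8$ is a disk inside $\Omega$ and $8\varrho\kappa<1$. Fix also
\[
\beta_1>\beta_2>0,\qquad\beta_1-\beta_2=\omega_0,\qquad i\beta_1,\,i\beta_2\notin\operatorname{spec}\cL .
\]

Three more parameters are chosen, in this order: a small $\vartheta>0$, a small $\delta\in(0,\frac1{100}]$, and a large integer $k$. A fourth parameter $\tau\in[\frac12,2]$ is used for tuning. Constants $C$ and symbols $O(\cdot)$ are uniform in $k$ and $\tau$. Constants $C_*$ are in addition independent of $\vartheta$, $\delta$ and the profile chosen below.

\subsection*{The vortex}
Let $U(r)$ be smooth and supported in $(\varrho,5\varrho)$. Define $u_*=rUe_\varphi$ and
\begin{equation}\label{steady}
\gamma\,\sigma_*'=rU(U+f),\qquad\sigma_*=0\ \text{ for }r\ge5\varrho,
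\end{equation}
where $\rho_*=e^{\sigma_*}$ and $\gamma=p'(\rho_*)$. Then $W_*=(\sigma_*,u_*)$ is a steady solution. Its absolute vorticity is $\zeta=f+2U+rU'$, and its potential vorticity $q=\zeta/\rho_*$ satisfies
\begin{equation}\label{qprime}
\rho_*q'=rU''+3U'-\zeta\,rU(U+f)/\gamma .
\end{equation}

Let $I=[2\varrho,4\varrho]$, $r_2=3\varrho$ and $r_1=r_2e^\delta$. Choose $g\in C_c^\infty((\varrho,5\varrho))$ with $0\le g<2\beta_1$ and the following properties.
\begin{itemize}
\item Near $r_j$, $g=\beta_j+(r-r_j)^6$, for $j=1,2$. On $I\setminus\{r_2\}$, $g>\beta_2$.
\item In $I\setminus\{r_1\}$, $g$ takes the value $\beta_1$ at exactly one point $r_0\in(r_2,r_1)$. There $g'(r_0)>0$, and $rg''+3g'=f^2rg$ near $r_0$.
\end{itemize}
Take cutoffs $\chi_j\ge0$ with small disjoint supports, equal to $1$ near $r_j$, for $j=0,1,2$. For a small constant $b>0$, set $b_k=b$ if $f\ne0$ and $b_k=b/k^2$ if $f=0$. Away from $r_0$ we put
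\[
U=\frac\tau k\Big(g+b_k\sum_{j=1,2}\chi_j\,(r-r_j)^2\Big).
\]
Near $r_0$ we make $q$ constant. To do so, integrate \eqref{steady} inward across the support of $\chi_0$, together with
\[
rU''+3U'=(1-\chi_0)\frac\tau k(rg''+3g')+\chi_0\,\zeta\,rU(U+f)/\gamma .
\]
For $kU/\tau$ this is an $O(1/k)$ perturbation of a linear equation solved by $g$. So $U-\tau g/k=O(k^{-2})$, with all derivatives in $r$ and $\tau$. We cut this difference off at slightly smaller radii and continue $\sigma_*$ by \eqref{steady}.

As a result, $q'=0$ on a fixed neighborhood of $r_0$ and $|U|\le5\beta_1/k$. Moreover $W_*$ and $\pa_\tau W_*$ are $O(1/k)$ in every $C^l$.

Let $A=DF(W_*)=-\cL+R$. The operator $R$ has first order and commutes with rotations. Its coefficients are supported in $\overline\disk_5$ and, with their $\tau$ derivatives, are $O(1/k)$ in every $C^l$. With $D_*=\pt+U\pa_\varphi$, the equation $\pt y=Ay$ reads in $\disk_8$
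\begin{equation}\label{lin}
\begin{gathered}
D_*\sigma+\rho_*^{-1}\dv(\rho_*u)=0,\\
D_*v-(f+2U)w+\pa_r(\gamma\sigma)=0,\qquad D_*w+\zeta v+r^{-1}\pa_\varphi(\gamma\sigma)=0 .
\end{gathered}
\end{equation}

\subsection*{Two trapped waves}
Given a real $c=O(1/k)$, put $V=r(U-c)$ and $\mu=(1-V^2/\gamma)^{-1}$. For a function $\psi(r)$ set
\begin{equation}\label{mode}
\sigma=\frac\mu\gamma\Big(\frac{V\psi'}{\rho_*}-q\psi\Big),\qquad v=\frac{ik\psi}{r\rho_*},\qquad w=\mu\Big(\frac{Vq\psi}\gamma-\frac{\psi'}{\rho_*}\Big).
\end{equation}
Then $\rho_*(w+V\sigma)=-\psi'$ and $\gamma\sigma=-Vw-q\psi$. These two identities say that $(\sigma,v,w)e^{ik(\varphi-ct)}$ solves the first and third equations of \eqref{lin}. They also reduce the left side of the second equation to
\[
V\Big(-\frac{k^2\psi}{r^2\rho_*}-\frac{(rw)'}r+\zeta\sigma\Big)-q'\psi .
\]
Substitute \eqref{mode} and use the variable $s=\log r$. This expression vanishes if
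\begin{equation}\label{SL}
-\pa_s(a\,\pa_s\psi)+\Big(\frac{k^2}{\rho_*}+\cV\Big)\psi=0,
\end{equation}
where $a=\mu/\rho_*=1+O(1/k)$ and
\[
\cV=\frac{rq'}{U-c}+\frac{r^2\mu\rho_*q^2}\gamma+r\Big(\frac{r\mu Vq}\gamma\Big)'=\frac{rq'}{U-c}+O(1).
\]
The quotient is understood to be zero near $r_0$. Let $s_j=\log r_j$, and let $I_k$ be the part of $I$ at $s$-distance at least $1/k$ from the endpoints.

\begin{lemma}\label{lem:modes}
For $j=1,2$ there is a speed $c_j(\tau)$, with $kc_j=\tau\beta_j+O(k^{-2})$ in $C^1([\frac12,2])$, for which \eqref{SL} has a solution $\psi_j$ that is positive inside $I$ and vanishes at its endpoints. With the normalization $\psi_j(r_j)=1$,
\begin{gather}
\psi_j+k^{-1}|\pa_s\psi_j|\le Ce^{-k|s-s_j|}\ \text{ on }I,\qquad\psi_j\ge C^{-1}e^{-k|s-s_j|}\ \text{ on }I_k,\label{decay}\\
\int_{I_k}\Big|\frac{\pa_s\psi_j}{\psi_j}+k\sgn(s-s_j)\Big|\,ds\le C.\label{logder}
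\end{gather}
\end{lemma}
\begin{proof}
Write $x=r-r_j$ and $c=\frac\tau k(\beta_j-b_k\nu^2k^{-2})$, with $\nu$ in a compact subset of $(0,\infty)$. Near $r_j$,
\[
U-c=\frac\tau k\big(b_k(\nu^2k^{-2}+x^2)+x^6\big).
\]
There the first two terms of \eqref{qprime} are bounded by $C_*(b_k+x^4)/k$. The quantity $\zeta rU(U+f)/\gamma$ is positive and comparable to $b_k/(bk)$ for small $x$, uniformly in $b$. We fix $b$ so small that this last term dominates for $|x|\le k^{-3/4}$. Away from $r_j$ we have $q'=O(1/k)$, and $|U-c|\ge1/(Ck)$ wherever $q'\ne0$ in $I$. Hence, for large $k$,
\begin{equation}\label{well}
\begin{aligned}
|\cV|+|\pa_\tau\cV|&\le\frac{C_1}{\nu^2k^{-2}+x^2}&&\text{on }I,\\
\frac{rq'}{U-c}&\le-\frac{C_1^{-1}}{\nu^2k^{-2}+x^2}&&\text{for }|x|\le k^{-3/4},
\end{aligned}
\end{equation}
with $C_1$ independent of the range of $\nu$. (In the first bound, the term $x^4$ is compared with $x^6$ if $|x|\ge\nu/k$, and is at most $b_k$ otherwise.)

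Let $\lambda(\tau,\nu)$ be the lowest Dirichlet eigenvalue on $I$ of the operator in \eqref{SL}. It is simple and smooth in $(\tau,\nu)$. By the first bound, $\lambda>0$ at a large fixed $\nu=\nu_+$. A Schr\"odinger form on the line with a negative potential takes a negative value on some $\phi\in C_c^\infty(\mR)$. Testing with $\phi(k(s-s_j)/\nu)$ and using the second bound, we get $\lambda<0$ at a small fixed $\nu=\nu_-$.

Consider any zero of $\lambda$ with $\nu\in[\nu_-,\nu_+]$, and let $\psi>0$ be the ground state with $\psi(r_j)=1$. The function $h=a\,\pa_s\psi/\psi$ solves $\pa_sh=k^2/\rho_*+\cV-h^2/a$. We have $|h|\le Ck$ on $I_k$, because otherwise $h$ would blow up within distance $1/k$ on one side. Therefore
\[
\pa_sh=k^2-h^2+\tilde\cV,\qquad\int_{I_k}|\tilde\cV|\,ds\le Ck .
\]
Outside an interval $|s-s_j|\le C/k$, the function $a\,\pa_s\psi$ is increasing. So $h>0$ to the left of this interval and $h<0$ to its right. On the left,
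\[
\pa_s|h-k|\le-k|h-k|+|\tilde\cV|,
\]
so the integral of $|h-k|$ over that part of $I_k$ is $O(1)$. The right side is symmetric, and the middle interval contributes $O(1)$. This proves \eqref{logder}, and \eqref{decay} on $I_k$ follows by integration. On $I\setminus I_k$, both $\psi$ and $a|\pa_s\psi|$ decrease toward the endpoints.

It remains to control the dependence on $\tau$. By \eqref{well}, the $\nu$ derivative of $rq'/(U-c)$ is at least $k^2/C$ for $|x|\le1/k$. It is nonnegative for $|x|\le k^{-3/4}$ and $O(k^{3/2})$ elsewhere. The parameter derivatives of $a$ and $\rho_*$ are $O(1/k)$, and those of the other terms of $\cV$ are $O(1)$. First-order perturbation theory and \eqref{decay} give
\[
\pa_\nu\lambda\ge k^2/C,\qquad|\pa_\tau\lambda|\le Ck^2\qquad\text{at every zero of }\lambda .
\]
So for each $\tau$ the zero $\nu_j(\tau)$ is unique, and it is $C^1$ with $|\nu_j'|\le C$.
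\end{proof}

Let $Y_j$ be the field \eqref{mode} built from $\psi_j$ and $c_j$, multiplied by $e^{ik\varphi}$ and by a radial cutoff. The cutoff is supported inside $I$ and equals $1$ on $[2.2\varrho,3.8\varrho]$. Every derivative of the coefficients of \eqref{SL} is bounded by a power of $k$, and $|s-s_j|\ge\frac15$ where the cutoff varies. Thus \eqref{decay} gives
\begin{equation}\label{quasi}
\|Y_j\|_{m+2}\le k^C,\qquad\|(A+ikc_j)Y_j\|_m\le k^Ce^{-k/5}.
\end{equation}
The beat frequency of the two waves is
\begin{equation}\label{beat}
\omega(\tau)=k(c_1-c_2)=\tau\omega_0+O(k^{-2})\qquad\text{in }C^1([\tfrac12,2]).
\end{equation}

\subsection*{The sound wave}
The wall couples all angular wavenumbers, and the high ones have critical layers inside the vortex. We therefore truncate. On $\disk_8$, let $\Pi_<$ keep the angular Fourier modes $|n|\le\vartheta k$ of $(\sigma,v,w)$, and let $\Pi_>=1-\Pi_<$. For rotation-invariant norms these are orthogonal projections in every $H^l(\disk_j)$. They commute with $\cL$, $\cK$ and $R$ in $\disk_8$. Put
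\[
R_<=R\Pi_<,\qquad R_>=R\Pi_>,\qquad\tilde A=-\cL+R_< .
\]
Up to a multiplication operator of size $O(1/k)$, $Ry$ equals $-U\pa_\varphi y-\cL((\gamma-1)\sigma,0)$. Leibniz' rule and $|U|\le5\beta_1/k$ give
\begin{equation}\label{small}
\|U\pa_\varphi\Pi_<y\|_l\le(C_*\vartheta+C/k)\|y\|_l,\qquad l\le m+3.
\end{equation}
Indeed, when a derivative falls on $U$, we count $\pa_\varphi$ as an ordinary derivative.

\begin{lemma}\label{lem:sound}
If $\vartheta\le1/C_*$, there is $\tau=1+O(1/k)$ with the following property. For $\omega=\omega(\tau)$, some functional $\Lambda(y)=(y,y^\sharp)$ satisfies
\[
\Lambda\big((\tilde A+i\omega)y\big)=0\qquad\text{for all }y\in\bX^m .
\]
Moreover $\|y^\sharp-y^0\|_{C^1}\le C/k$ for some $y^0\in\cN$ with $\|y^0\|_0\le C$ and $|\sigma^0(0)|\ge1/C$.
\end{lemma}
\begin{proof}
Work in $H^6$, with domain $\{y\in\bX^6:\cL y\in H^6\}$. By \eqref{small},
\[
\|R_<y\|_6\le(C_*\vartheta+C/k)(\|y\|_6+\|\cL y\|_6).
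\]
Fix a circle of radius less than $\omega_0/4$ that isolates $-i\omega_0$ in the spectrum of $-\cL$. By a Neumann series, the Riesz projection of $\tilde A$ for this circle is close in norm to that of $-\cL$. So $\tilde A$ has $\dim\cN$ eigenvalues $-i\tilde\omega$ inside the circle, counted with multiplicity and continuous in $\tau$. Each eigenvector $\hat y$ with $\|\hat y\|_0=1$ has $\|\hat y\|_6\le C$. Since $(\cL-i\tilde\omega)\hat y=R_<\hat y=O(1/k)$ in $H^5$, we get
\begin{equation}\label{near}
\tilde\omega=\omega_0+O(1/k),\qquad\operatorname{dist}_{H^5}(\hat y,\cN)=O(1/k).
\end{equation}

We next construct left eigenvectors from the classical pseudo-energy (cf.\ \cite{Ripa}). Define $\varpi(y)=\curl u-\zeta\sigma$ and
\[
\mathfrak e(y,\hat y)=\int\rho_*\Big(u\cdot\overline{\hat u}+\gamma\sigma\overline{\hat\sigma}+rU\big(\sigma\overline{\hat w}+w\overline{\hat\sigma}\big)\Big).
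\]
For real $y$ with $\pt y=Ay$, equations \eqref{lin} and integration by parts give $D_*\varpi=-\rho_*q'v$ and
\begin{gather*}
\frac d{dt}\int\frac{\rho_*}2\big(|u|^2+\gamma\sigma^2\big)=-\int\rho_*rU'vw,\\
\frac d{dt}\int\rho_*rU\sigma w=\int\rho_*rU'vw+\int\rho_*rUv\varpi .
\end{gather*}
These are identities at a fixed time. Adding and polarizing them,
\begin{equation}\label{pseudo}
\mathfrak e(Ay,\hat y)+\mathfrak e(y,A\hat y)=\int\rho_*rU\big(v\,\overline{\varpi(\hat y)}+\varpi(y)\,\overline{\hat v}\big).
\end{equation}
Write $y_<=\Pi_<y$ and $\mathfrak e=(\cdot,\cdot)+\mathfrak e_1$, and put $\tilde{\mathfrak e}(y,\hat y)=(y,\hat y)+\mathfrak e_1(y_<,\hat y_<)$. Apart from $(\cL y,\hat y)+(y,\cL\hat y)=0$, all terms of \eqref{pseudo} are rotation-invariant integrals over $\disk_5$, and so they split over angular modes. Hence \eqref{pseudo} holds with $\tilde{\mathfrak e},\tilde A$ on the left and $y_<,\hat y_<$ on the right.

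Now let $\tilde A\hat y=-i\tilde\omega\hat y$ and $\|\hat y\|_0=1$. Since $|nU-\tilde\omega|\ge\omega_0/2$ for $|n|\le\vartheta k$, the radial displacement
\[
d=(U\pa_\varphi-i\tilde\omega)^{-1}\hat v_<
\]
is bounded in $H^6(\disk_5\setminus\disk_1)$. The equation for $\varpi$ gives $\varpi(\hat y_<)=-\rho_*q'd$. Define
\[
\Lambda_{\hat y}(y)=\tilde{\mathfrak e}(y,\hat y)-\int\rho_*rU\,\varpi(y_<)\,\bar d .
\]
Use the truncated form of \eqref{pseudo} and $\varpi(Ay_<)=-U\pa_\varphi\varpi(y_<)-\rho_*q'v_<$. The result is
\[
\Lambda_{\hat y}(\tilde Ay)=-i\,\overline{\tilde\omega}\,\Lambda_{\hat y}(y).
\]
After an integration by parts, $\Lambda_{\hat y}=(\cdot,y^\sharp)$ with $\|y^\sharp-\hat y\|_4\le C/k$. In particular $\Lambda_{\hat y}(\hat y)\neq0$. Taking $y=\hat y$ shows that $\tilde\omega$ is real. It also follows that $\hat y$ is not in the range of $\tilde A+i\tilde\omega$, so the eigenvalues are semisimple.

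Order the frequencies as continuous functions $\tilde\omega_1(\tau)\le\dots\le\tilde\omega_{\dim\cN}(\tau)$. By \eqref{beat}, for each $j$ there is $\tau_j$ with $\tilde\omega_j(\tau_j)=\omega(\tau_j)$, and $\tau_j=1+O(1/k)$ by \eqref{near}. Choose corresponding unit eigenvectors $\hat y_j$, mutually orthogonal when the $\tau_j$ coincide. If $\tau_j\ne\tau_l$, then
\[
|\omega(\tau_j)-\omega(\tau_l)|\,|\Lambda_{\hat y_l}(\hat y_j)|=\big|\Lambda_{\hat y_l}\big((\tilde A(\tau_j)-\tilde A(\tau_l))\hat y_j\big)\big|\le\frac Ck|\tau_j-\tau_l|,
\]
so $(\hat y_j,\hat y_l)=O(1/k)$ by \eqref{beat}. By \eqref{near}, the $\hat y_j$ are within $O(1/k)$ in $H^5$ of an orthonormal basis of $\cN$. One element $y^0$ of that basis has $|\sigma^0(0)|\ge1/C$. We take the corresponding $\tau_j$ and $\Lambda_{\hat y_j}$.
\end{proof}

\subsection*{The interaction coefficient}
Fix this $\tau$. For $\theta\in(\mR/2\pi\mathbf Z)^2$ put
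\[
Y(\theta)=Y_1e^{i\theta_1}+Y_2e^{i\theta_2}+\cc,\qquad\pa=-k(c_1\pa_{\theta_1}+c_2\pa_{\theta_2}).
\]
Let $\av\cdot$ denote the Fourier coefficient of $e^{i(\theta_1-\theta_2)}$, so that $\av{\pa\phi}=-i\omega\av\phi$. Write
\[
F(W_*+y)=Ay+Z(y),
\]
and let $Z_2$ be the quadratic part of $Z$. The resonant forcing $\Xi=\av{Z_2(Y)}$ is smooth, axisymmetric and supported in $\disk_5$.

\begin{lemma}\label{lem:coef}
$|\Lambda(\Xi)|\ge C^{-1}k^2e^{-k\delta}$.
\end{lemma}
\begin{proof}
We first put the forcing in Lighthill's form. Let $M_1y+M_2(y)$ be the linear and quadratic parts of the map $y\mapsto(\rho,\rho u)$ at $W_*$. In these conservative variables the only nonlinear term of the system is the divergence of $\rho u\otimes u+p(\rho)\mathrm I$. The quadratic part of this flux, in the direction $M_1y$, is
\[
\Sigma(y)=\rho_*\,u\otimes u+\tfrac12p''(\rho_*)\rho_*^2\sigma^2\,\mathrm I .
\]
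Comparing quadratic terms in the two forms of the system gives
\[
M_1Z_2(y)+DM_2(y)Ay=M_1AM_1^{-1}M_2(y)-(0,\dv\Sigma(y)).
\]
Take $y=Y$, replace $AY$ by $\pa Y$ using \eqref{quasi}, and apply $\av\cdot$. With $\Sigma=\av{\Sigma(Y)}$ and $y_2=M_1^{-1}\av{M_2(Y)}$, we obtain
\[
\Xi=(A+i\omega)y_2-(0,\rho_*^{-1}\dv\Sigma)+O(e^{-k/6})\quad\text{in }L^2.
\]
The field $y_2$ is axisymmetric and compactly supported, so $Ay_2=\tilde Ay_2$. By Lemma \ref{lem:sound},
\begin{equation}\label{stress}
\Lambda(\Xi)=\int\Sigma:\nabla\overline{u^0}+O\big(k^{-1}\|\Sigma\|_{L^1}+e^{-k/6}\big).
\end{equation}

Up to errors $O(e^{-k|s-s_j|})$, the fields \eqref{mode} are $\sigma_j=0$, $v_j=ik\psi_j/r$ and $w_j=-\pa_s\psi_j/r$. The product $e^{-k|s-s_1|}e^{-k|s-s_2|}$ equals $e^{-k\delta}$ between the two circles, and its integral outside them is $O(e^{-k\delta}/k)$. Between the circles, \eqref{logder} allows us to replace $\pa_s\psi_1$ by $k\psi_1$ and $\pa_s\psi_2$ by $-k\psi_2$. In the frame $(e_r,e_\varphi)$ we get
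\[
\Sigma=\frac{2k^2\psi_1\psi_2}{r^2}\,\mathbf 1_{[r_2,r_1]}\begin{pmatrix}1&i\\i&-1\end{pmatrix}+O(ke^{-k\delta})\quad\text{in }L^1 .
\]

Only the axisymmetric part of $y^0$ contributes to \eqref{stress}. From $\cL y^0=i\omega_0y^0$, this part is given in terms of Bessel functions by
\[
\sigma=\sigma^0(0)J_0(\kappa r),\qquad v=\frac{i\omega_0}\kappa\sigma^0(0)J_1(\kappa r),\qquad w=-\frac{if}{\omega_0}v .
\]
The contraction of the matrix above with the conjugate velocity gradient is
\[
\Big(\bar v'-\frac{\bar v}r\Big)+i\Big(\bar w'-\frac{\bar w}r\Big)=i(\omega_0-f)\,\overline{\sigma^0(0)}\,J_2(\kappa r).
\]
Consequently
\[
\Lambda(\Xi)=4\pi i(\omega_0-f)\,\overline{\sigma^0(0)}\,k^2\int_{r_2}^{r_1}\psi_1\psi_2\,J_2(\kappa r)\,\frac{dr}r+O(ke^{-k\delta}).
\]
Here $J_2(\kappa r)>0$ because $0<\kappa r<1$, and $\psi_1\psi_2\ge C^{-1}e^{-k\delta}$ by \eqref{decay}.
\end{proof}

\section{Estimates on Resonant Interaction and Nonexistence}\label{sec:non}
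Two lemmas prepare the proof. The first will remove the truncation. It says that a sound field of high angular wavenumber and bounded frequency hardly reaches the vortex.

\begin{lemma}\label{lem:local}
Let $y\in H^m(\disk_8)$ satisfy $y=\Pi_>y$ and $\cK y=0$. Then
\[
\|y\|_{H^m(\disk_6)}\le C\|(\cL-i\omega)y\|_{H^{m-1}(\disk_8)}+C(7/8)^{\vartheta k}\|y\|_{L^2(\disk_8)} .
\]
\end{lemma}
\begin{proof}
Put $h=(\cL-i\omega)y$ and $\tilde\kappa^2=\omega^2-f^2$, so that $8\varrho\tilde\kappa<1$ for large $k$. From $\cK y=0$ we get $\cL^2y=(\Delta-f^2)y$, and hence $(\Delta+\tilde\kappa^2)y=(\cL+i\omega)h$. Let $y_1$ solve this equation with zero Dirichlet data on $\pa\disk_8$. Then $\|y_1\|_{H^m(\disk_8)}\le C\|h\|_{H^{m-1}(\disk_8)}$.

The Cartesian components of $y-y_1$ are series in $J_{|n|}(\tilde\kappa r)e^{in\varphi}$ with $|n|\ge\vartheta k-1$. For $0\le x\le1$, $J_n(x)$ is comparable to $(x/2)^n/n!$, uniformly in $n\ge0$. So
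\[
\|y-y_1\|_{L^2(\disk_7)}\le C(7/8)^{\vartheta k}\|y-y_1\|_{L^2(\disk_8)}.
\]
Interior regularity finishes the proof.
\end{proof}

The second lemma adapts the projection $\cP$ to the vortex. Let $\bE^l_<$ be the closed subspace of those $z\in\bE^l$ for which $\Pi_>\cK z=0$ in $\disk_8$.

\begin{lemma}\label{lem:S}
Let $\vartheta\le1/C_*$. There are real operators $G:\cQ H^{l-1}\to\bE^l_<$ and $A':\bE^l\to\bE^l_<$, the same for $l=m$ and $l=m+1$, with $\|G\|\le C/k$ and $\|A'\|\le\omega_0/2$, such that $S=\cP-G\cQ$ satisfies
\begin{equation}\label{inter}
S\tilde A=A'S\quad\text{on }\bX^m .
\end{equation}
If $y\in\bX^m$ and $Sy\in\bE^m_<$, then $\cK\Pi_>y=0$ and
\begin{equation}\label{high}
\|SR_>y\|_m+\|R_>y\|_{m-1}\le\frac Ck\|\Pi_>y\|_{H^m(\disk_6)} .
\end{equation}
If $y\in\bX^m$ and $Sy=0$, then
\begin{equation}\label{nonres}
\|y\|_m\le C\|(A+i\lambda)y\|_{m-1}\qquad\text{for }\lambda\in\{0,kc_1,kc_2\}.
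\end{equation}
\end{lemma}
\begin{proof}
The operator $\cK R+u_*\cn\cK$ has first order, with coefficients $O(1/k)$. So \eqref{Pest} gives
\begin{equation}\label{gain}
\|\cP Ry\|_l\le\frac Ck\|y\|_{H^l(\disk_6)}\qquad\text{if }\cK y=0\text{ in }\disk_8 .
\end{equation}
Decompose $\tilde A$ into blocks with respect to $\cP$ and $\cQ$.
\begin{itemize}
\item $A_{11}=\cP R_<:\bE^l\to\bE^l_<$ has norm at most $C_*\vartheta+C/k$, by \eqref{small} and $\cP\cL=0$.
\item $A_{12}=\cP R_<:\cQ\bX^l\to\bE^l_<$ has norm $O(1/k)$, by \eqref{gain}.
\item $A_{21}=\cQ R_<:\bE^l\to\cQ H^{l-1}$ has norm $O(1/k)$.
\item $A_{22}=-\cL+\cQ R_<:\cQ\bX^l\to\cQ H^{l-1}$ has an inverse of norm at most $C_*$, by Proposition \ref{prop:ell}.
\end{itemize}
Therefore
\[
G\mapsto(A_{12}+A_{11}G-GA_{21}G)A_{22}^{-1}
\]
is a contraction on the unit ball of the operators that are bounded from $\cQ H^{l-1}$ to $\bE^l_<$ for both values of $l$. Its fixed point has norm $O(1/k)$. With $A'=A_{11}-GA_{21}$, the fixed point equation is equivalent to \eqref{inter}.

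If $Sy\in\bE^m_<$, then $\cP y=Sy+G\cQ y\in\bE^m_<$. Hence $\cK\Pi_>y=0$, and \eqref{high} follows from \eqref{gain}. If $Sy=0$, then $\|y\|_m\le C\|\cQ y\|_m$ and
\[
\cQ(A+i\lambda)y=(i\lambda-\cL)\cQ y+O(k^{-1}\|y\|_m)\quad\text{in }H^{m-1}.
\]
Since $kc_j\to\beta_j$, Proposition \ref{prop:ell}(ii) gives \eqref{nonres}.
\end{proof}

We fix $\vartheta$ as these lemmas require. It does not depend on $\delta$.

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
Put
\[
\eta=\exp\Big(-\frac{3k\delta}{2\alpha-1}\Big),
\]
and fix $\delta$ so small that $e^{-k/6}+(7/8)^{\vartheta k}\le\eta^3$ for large $k$. Let $k=\lceil C_0/\ep\rceil$ with $C_0$ large. Divide $Y$ by a power of $k$. By \eqref{quasi} and Lemma \ref{lem:coef} we may then assume
\begin{equation}\label{norm}
\|Y\|_{m+2}\le1,\qquad\|\pa Y-AY\|_m\le\eta^3,\qquad|\Lambda(\Xi)|\ge e^{-2k\delta}.
\end{equation}
Suppose that $\|\fD(z)\|_{m-1}\le\eta^3$ whenever $\|z\|_{m+1}<\ep$. We derive a contradiction for small $\ep$. This proves the lower bound, because $\eta^3\ge e^{-C/\ep}$. From now on constants may depend on $M$.

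\emph{Step 1: a chart near the vortex.} For $\xi\in\bE^m$ with $\|\xi\|_m<\ep/8$, solve
\[
z=\xi+SW_*+G\Phi(z)
\]
by contraction in the ball $\|z\|_m\le\ep/2$. Set $y(\xi)=B(z)-W_*$. Then $Sy(\xi)=\xi$ and $\|y(\xi)\|_m\le C\ep$. The derivative $Dy$ is bounded and $\alpha$-H\"older, with constants $C$.

If $\|\xi\|_{m+1}<\ep/8$, then $\|z\|_{m+1}<\ep$, since $G$ gains a derivative and $C_0$ is large. The vector $F(B(z))-\fD(z)$ is tangent to the graph, so it is fixed by $Dy(\xi)S$. Also $S\fD=-G\fD=O(\eta^3)$ in $H^m$. Thus $y=y(\xi)$ satisfies
\begin{equation}\label{tangent}
Ay+Z(y)=Dy(\xi)\,S\big(Ay+Z(y)\big)+O(\eta^3)\quad\text{in }H^{m-1}.
\end{equation}

The norm $\en y=\|y\|_m+\|Sy\|_{m+1}$ controls $\|\cP y\|_{m+1}$. The map $Z$ is smooth from $H^m$ to $H^{m-1}$, and $\cP Z(y)=-\cP(u\cn y)$ obeys \eqref{bil}. Hence $Z_2$ and $SZ_2$ are bounded quadratic maps for this norm, with values in $H^{m-1}$ and $H^m$ respectively. The remainders $Z-Z_2$ and $S(Z-Z_2)$ are $O(\en y^3)$ in the same spaces.

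\emph{Step 2: the vortex is almost on the graph.} Let $y_0=y(0)$, so that $Sy_0=0$. By \eqref{inter}, $SAy_0=SR_>y_0$. Then \eqref{nonres}, \eqref{tangent} and \eqref{high} give
\[
\|y_0\|_m\le C\|Ay_0\|_{m-1}\le C(k^{-1}+\ep)\|y_0\|_m+C\eta^3 .
\]
Hence $\|y_0\|_m\le C\eta^3$.

\emph{Step 3: a torus of states on the graph.} Since $\Xi$ is axisymmetric, $S\Xi\in\bE^{m+1}_<$. So $\xi_2=(-i\omega-A')^{-1}S\Xi$ lies in $\bE^{m+1}_<$ and has norm $O(1)$. Define
\[
\xi(\theta)=\eta SY(\theta)+\eta^2\big(\xi_2e^{i(\theta_1-\theta_2)}+\cc\big),\qquad y=y(\xi(\theta))=\eta Y+y' .
\]
Then $\en y\le C\eta$. Also $Sy'$ is the $\eta^2$ term of $\xi$. In particular $Sy'\in\bE^{m+1}_<$, so \eqref{high} applies to $y'$ and to its Fourier coefficients in $\theta$.

Let $e=\pa\xi-S(Ay+Z(y))$. By \eqref{inter}, \eqref{norm} and the choice of $\xi_2$,
\begin{equation}\label{e}
e=\eta^2\big(S\Xi\,e^{i(\theta_1-\theta_2)}+\cc\big)-SZ(y)-SR_>y'+O(\eta^3)\quad\text{in }H^m .
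\end{equation}
In particular $e=O(\eta)$. The chain rule $\pa y=Dy(\xi)\pa\xi$ and \eqref{tangent} give
\begin{equation}\label{y}
(\pa-A)y'=Z(y)+Dy(\xi)e+O(\eta^3)\quad\text{in }H^{m-1}.
\end{equation}

\emph{Step 4: the two waves are almost tangent to the graph.} Let $y'_j$ be the coefficient of $e^{i\theta_j}$ in $y'$. By Step 2 and Taylor's formula, $y=\eta\,Dy(0)SY+O(\eta^{1+\alpha})$. Hence
\[
y'=y_1'e^{i\theta_1}+y_2'e^{i\theta_2}+\cc+O(\eta^{1+\alpha})\quad\text{in }H^m .
\]
In \eqref{y} we may replace $Dy(\xi)$ by $Dy(0)$ at the cost of $O(\eta^{1+\alpha})$. With \eqref{e} this gives
\[
(A+ikc_j)y_j'=Dy(0)SR_>y_j'+O(\eta^{1+\alpha})\quad\text{in }H^{m-1}.
\]
Since $Sy_j'=0$, \eqref{nonres} and \eqref{high} yield $\|y_j'\|_m\le C\eta^{1+\alpha}$. Therefore
\[
\en{y'}\le C\eta^{1+\alpha},\qquad\|e\|_m\le C\eta^{1+\alpha}.
\]

\emph{Step 5: the resonant harmonic.} We now have $\av{Z(y)}=\eta^2\Xi+O(\eta^{2+\alpha})$ in $H^{m-1}$. The same holds in $H^m$ after applying $S$. Moreover $(Dy(\xi)-Dy(0))e=O(\eta^{1+2\alpha})$. Put $y_3=\av{y'}$. Then \eqref{e} and \eqref{y} give
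\[
\av e=-SR_>y_3+O(\eta^{1+2\alpha}),\qquad(A+i\omega)y_3=-\eta^2\Xi-Dy(0)\av e+O(\eta^{1+2\alpha}),
\]
in $H^m$ and $H^{m-1}$ respectively. By \eqref{high},
\begin{equation}\label{res}
\|(\tilde A+i\omega)y_3+\eta^2\Xi\|_{m-1}\le\frac Ck\|\Pi_>y_3\|_{H^m(\disk_6)}+C\eta^{1+2\alpha}.
\end{equation}
In $\disk_8$, the projection $\Pi_>$ maps the field on the left to $-(\cL-i\omega)\Pi_>y_3$. Lemma \ref{lem:local} therefore gives
\[
\|\Pi_>y_3\|_{H^m(\disk_6)}\le\frac Ck\|\Pi_>y_3\|_{H^m(\disk_6)}+C\eta^{1+2\alpha}.
\]
So the right side of \eqref{res} is $O(\eta^{1+2\alpha})$. Apply $\Lambda$, which annihilates $(\tilde A+i\omega)y_3$. We obtain
\[
e^{-2k\delta}\le|\Lambda(\Xi)|\le C\eta^{2\alpha-1}=Ce^{-3k\delta},
\]
which is false for large $k$.

Finally, a $C^{1,\alpha}$ balance relation with $\Phi(0)=0$ satisfies \eqref{class} on all small balls, with a single $M$. Its defect is therefore not identically zero. By Lemma \ref{lem:defect}, its graph is not invariant.
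\end{proof}

\section{Lagrangian Estimates and Exponential Accuracy}\label{sec:exp}
In this section the dimension is two or three, and $p$ and $\pa\Omega$ are real analytic. Let $\cG=\cL^{-1}\cQ$, where the inverse is that of Proposition \ref{prop:ell}(ii). The letters $\xi$ and $\zeta$ now denote a displacement and a slow variable in Lagrangian coordinates.

\begin{lemma}\label{lem:hol}
On a ball $\|\xi\|_m<4b_0$ of complex vector fields there are bounded holomorphic families $\cP_\xi$, $\cG_\xi$ of operators on $H^m$ such that, whenever $X=\id+\xi\in\Diff$,
\[
\cP_\xi(W\circ X)=(\cP W)\circ X,\qquad\cG_\xi(W\circ X)=(\cG W)\circ X .
\]
If $u\in H^m$ is real and tangent to $\pa\Omega$, then $D\cP_0[u]W=u\cn\cP W-\cP(u\cn W)$.
\end{lemma}
\begin{proof}
Define $\cL_\xi$ and $\cK_\xi$ by replacing $\nabla$ with $(\mathrm I+D\xi)^{-T}\nabla$. They are holomorphic in $\xi$ as operators from $H^m$ to $H^{m-1}$, since $H^{m-1}$ is an algebra. Extend $\nm$ analytically to a neighborhood of $\pa\Omega$. Its Taylor series shows that $\nm\circ(\id+\xi)$ is holomorphic in $\xi$, with values in the algebra $H^{m-1/2}(\pa\Omega)$.

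For $\lambda$ on a small circle around $0$, consider
\[
\cE_{\xi}W=\big((\lambda-\cL_\xi)W,\ \lambda\cK_\xi W,\ u\cdot\nm\circ(\id+\xi)\big),
\]
acting from $H^m$ to $H^{m-1}\times H^{m-1}\times H^{m-1/2}(\pa\Omega)$. The operator $\cE_0$ is injective. By \eqref{ell} and compactness it is bounded below, uniformly in $\lambda$. So for small $\xi$ the operator
\[
W\mapsto(\cE_0^*\cE_\xi)^{-1}\cE_0^*(W,\cK_\xi W,0)
\]
is bounded on $H^m$ and holomorphic in $\xi$.

Let $X\in\Diff$. The field $\tilde W=((\lambda-\cL)^{-1}(W\circ X^{-1}))\circ X$ solves $\cE_\xi\tilde W=(W,\cK_\xi W,0)$. Hence the operator above is the conjugated resolvent. Integrating it against $d\lambda/(2\pi i)$ and $-d\lambda/(2\pi i\lambda)$ defines $\cP_\xi$ and $\cG_\xi$. For the last statement, differentiate the first identity along the flow of $u$ for smooth $W$, and use density.
\end{proof}

Let $\Psi(\xi,\zeta)$ be a holomorphic $H^m$-valued function of $(\xi,\zeta)\in H^m\times H^m$, with velocity part $\Psi^u$. Define
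\[
\mathbf V[\Psi]=\big(\Psi^u,\ D\cP_\xi[\Psi^u]\Psi\big),\qquad\dot\Psi=D\Psi\;\mathbf V[\Psi].
\]
We shall see that $\mathbf V[\Psi]$ is the slow vector field and $\dot\Psi$ the material derivative. The iteration is
\begin{equation}\label{iter}
\Psi_0=\zeta,\qquad\Psi_{n+1}=\zeta-(1-\cP_\xi)N(\Psi_n)-\cG_\xi\dot\Psi_n .
\end{equation}
It does not involve $\ep$. We measure $(\xi,\zeta)$ in the norm $\max(\|\xi\|_m/b_0,\|\zeta\|_m/\ep)$, and let $\cO_a$ be the open ball of radius $a$.

\begin{lemma}\label{lem:iter}
There is a constant $K$ such that, for small $\ep$, $2K\ep\le h\le1$ and $n\le1/h$,
\[
d_n:=\sup_{\cO_{3-nh}}\|\Psi_{n+1}-\Psi_n\|_m\le K\ep^2(K\ep/h)^n .
\]
\end{lemma}
\begin{proof}
We prove at the same time that $\|\Psi_j\|_m\le4\ep$ and $\|D\Psi_j\|\le2\ep$ on $\cO_{3-nh}$ for $j\le n$. This holds for $n=0$. Under these bounds,
\[
|\mathbf V[\Psi_n]|\le C\ep,\qquad|\mathbf V[\Psi_n]-\mathbf V[\Psi_{n-1}]|\le Cd_{n-1}.
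\]
In particular $d_0\le C\ep^2$. For $n\ge1$ write
\[
\dot\Psi_n-\dot\Psi_{n-1}=D(\Psi_n-\Psi_{n-1})\mathbf V[\Psi_n]+D\Psi_{n-1}\big(\mathbf V[\Psi_n]-\mathbf V[\Psi_{n-1}]\big).
\]
Cauchy's estimate bounds $D(\Psi_n-\Psi_{n-1})$ by $d_{n-1}/h$. Since $N$ vanishes to second order,
\[
d_n\le C(\ep+\ep/h)d_{n-1}\le(K\ep/h)d_{n-1}.
\]
Finally $\sum d_j\le2K\ep^2\le\ep$ and $\sum d_j/h\le\ep$, which propagates the two auxiliary bounds.
\end{proof}

\begin{lemma}\label{lem:euler}
For real $z\in\bE^m$ put $B_n(z)=\Psi_n(0,z)$. Then $B_n(z)$ is real, lies in $\bX^m$ and satisfies $\cP B_n(z)=z$. For $X=\id+\xi\in\Diff$,
\begin{equation}\label{cov}
\Psi_n(\xi,z\circ X)=B_n(z)\circ X,\qquad\dot\Psi_n(\xi,z\circ X)=\dot\Psi_n(0,z)\circ X,
\end{equation}
provided both arguments lie in the domain. With $W=B_n(z)$,
\begin{equation}\label{resid}
-\dot\Psi_n(0,z)-\cL\big(W+N(W)\big)=\cL\big(B_{n+1}(z)-B_n(z)\big).
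\end{equation}
For $z\in\bE^{m+1}$, this is the defect of $B_n$.
\end{lemma}
\begin{proof}
Assume that the claims on $B_n$ and the first identity in \eqref{cov} hold, as they do for $n=0$. Let $\phi_t$ be the flow of the velocity $u$ of $W=B_n(z)$. Put
\[
X_t=\phi_t\circ X=\id+\xi_t,\qquad z_t=\cP(W\circ\phi_{-t}).
\]
Then $z_t\circ X_t=\cP_{\xi_t}(W\circ X)$. Thus $(\xi_t,z_t\circ X_t)$ is a $C^1$ curve whose velocity at $t=0$ is $\mathbf V[\Psi_n](\xi,z\circ X)$. It follows that
\begin{equation}\label{mat}
\dot\Psi_n(\xi,z\circ X)=\Big(\frac d{dt}\Big|_{t=0}B_n(z_t)\circ\phi_t\Big)\circ X .
\end{equation}
This proves the second identity in \eqref{cov} and shows that $\dot\Psi_n(0,z)$ is real. The claims for $n+1$ follow from \eqref{iter}, because $N$ has no velocity part and $\cG$ maps into $\cQ\bX^m$.

Let $z\in\bE^{m+1}$. Then $z_t=(\cP_{\phi_t-\id}W)\circ\phi_{-t}$ is differentiable in $H^m$ at $t=0$, with derivative
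\[
D\cP_0[u]W-u\cn z=\cP F(W).
\]
By \eqref{mat}, $\dot\Psi_n(0,z)=DB_n(z)\cP F(W)+u\cn W$. Hence the left side of \eqref{resid} is the defect, and $\cP\dot\Psi_n(0,z)=0$. Applying $\cL$ to \eqref{iter} now gives \eqref{resid}. The identity extends to $z\in\bE^m$ by continuity.
\end{proof}

To state the theorem, define $F_1=F$ and $F_{j+1}=DF_j\,F$. Thus $F_j(W)$ is $\pt^jW$ as computed from \eqref{Euler}. Data $W_0\in\bX^m$ are \emph{compatible} if the velocity of $F_j(W_0)$ is tangent to $\pa\Omega$ for $1\le j<m$.

\begin{theorem}\label{thm:exp}
There are $c,T>0$ such that, for small $\ep$, some balance relation has the properties in Theorem \ref{thm:main}(b) and also the following ones. Let $z_0\in\bE^m$ with $\|z_0\|_m\le\ep/2$.
\begin{itemize}
\item[(i)] The closed slow equation $\pt z=\cP F(B(z))$, $z(0)=z_0$, has a solution in $C([0,T/\ep];\bE^m)$ with $\|z\|_m<\ep$.
\item[(ii)] Let $W\in C([0,T/\ep];\bX^m)$ solve \eqref{Euler} with $\|W\|_m\le M\ep$, where $M\ep$ is small. Then on this interval
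\[
\|W(t)-B(z(t))\|_0\le C_M\big(\|W(0)-B(z_0)\|_0+e^{-c/\ep}\big).
\]
\item[(iii)] There are compatible data $W_0$ with $\|W_0-B(z_0)\|_m\le e^{-c/\ep}$.
\end{itemize}
\end{theorem}
\begin{proof}
Take $h=2K\ep$, $n=\lfloor1/h\rfloor$ and $B=B_n$. By Lemma \ref{lem:iter}, on $\cO_2$ we have
\[
\|\Psi_n-\zeta\|_m\le2K\ep^2,\qquad\|\Psi_{n+1}-\Psi_n\|_m\le K\ep^22^{-n}.
\]
Cauchy's estimates and Lemma \ref{lem:euler} give Theorem \ref{thm:main}(b). Below, $c$ may decrease from line to line.

The vector field $\mathbf V[\Psi_n]$ is holomorphic and $O(\ep)$ on $\cO_2$. For small $T$, its integral curve through $(0,z_0)$ therefore exists for complex $|t|\le2T/\ep$, and it moves a distance $O(T)$. Consider the set of pairs $(X-\id,z\circ X)$ with $X\in\Diff$ and real $z\in\bE^m$. It is closed in $\cO_2$ if $b_0$ is small. The curves in the proof of Lemma \ref{lem:euler} show that $\mathbf V[\Psi_n]$ is tangent to it in $\cO_1$. A locally Lipschitz vector field tangent to a closed set leaves that set invariant \cite{Brezis}. So for $0\le t\le T/\ep$ the curve has the form $(X(t)-\id,z(t)\circ X(t))$, with $\|z(t)\|_m<\ep$.

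The map $X(t)$ is the flow of the velocity of $W^a=B(z(t))$. By \eqref{cov} and \eqref{resid},
\begin{equation}\label{app}
\pt W^a=F(W^a)-\cL\Theta,\qquad\Theta=(B_{n+1}-B_n)(z(t)).
\end{equation}
Applying $\cP$ gives (i).

For (ii), subtract \eqref{app} from \eqref{Euler} and use the symmetrizer $\operatorname{diag}(p'(e^\sigma),\mathrm I)$. The boundary terms vanish and the Coriolis term is skew. All first derivatives of $W$ and $W^a$ are bounded by $C_M\ep$. Hence the weighted $L^2$ norm $E$ of $W-W^a$ satisfies $E'\le C_M\ep E+Ce^{-c/\ep}$, and Gronwall's lemma applies.

For (iii), note that $W^a\circ X$ and $\Theta\circ X$ are holomorphic in $t$ with values in $H^m$. So their material derivatives of order at most $m$ are $O(\ep)$ and $O(e^{-c/\ep})$, respectively, in $H^m$. The same bounds follow for $\pt^jW^a$ and $\pt^j\Theta$ in $H^{m-j}$. Differentiating \eqref{app} repeatedly, we get
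\[
\pt^jW^a=F_j(W^a)+O(e^{-c/\ep})\quad\text{in }H^{m-j},\qquad1\le j<m .
\]
The left side satisfies the boundary condition. Hence the smooth map
\[
\mathcal C:\bX^m\to\prod_{j=1}^{m-1}H^{m-j-1/2}(\pa\Omega),\qquad\mathcal C(W)=\big(F_j(W)^u\cdot\nm\big)_j,
\]
is $O(e^{-c/\ep})$ at $B(z_0)$.

The $j$th component of $D\mathcal C(0)W$ is $-\pa_\nm^j\sigma$ for odd $j$ and $\pa_\nm^ju\cdot\nm$ for even $j$, plus terms of order at most $j$ with fewer normal derivatives. By the trace theorem this triangular map is onto. The implicit function theorem then gives a zero of $\mathcal C$ within $O(e^{-c/\ep})$ of $B(z_0)$.
\end{proof}

\begin{remark}
For the Euler and rotating shallow water systems, compatible data of size $\ep$ in $H^m$ generate solutions of size $O(\ep)$ on a time interval of order $1/\ep$ \cite{Cheng,Cheng2}. After decreasing $T$, the data in (iii) therefore produce solutions to which (ii) applies. By interpolation these solutions follow the slow equation with an exponentially small error in $H^{m-1}$.
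\end{remark}

\section{Application to the Mach Number Expansion}\label{sec:div}
The two bounds together determine the growth of the formal series. We take $\|\Phi^{(n)}\|$ to be the supremum over the complex unit ball of $\bE^m$. By polarization, using the real ball changes it by a factor of at most $(2e)^n$.

\begin{corollary}\label{cor:div}
Theorem \ref{thm:main}(c) holds.
\end{corollary}
\begin{proof}
In degree $n$, the equation $\fD=0$ prescribes $\cL\Phi^{(n)}$ in terms of lower degrees. Uniqueness follows, since $\cL$ is injective on $\cQ\bX^m$. Lemma \ref{lem:iter} with $h=1/n$ and $\ep\to0$ shows that $B_{n+1}-B_n=O(\|z\|_m^{n+2})$. Thus the Taylor coefficients of $B_n$ stabilize, and by \eqref{resid} the limiting series is a formal solution. Its term $\Phi^{(n)}$ is the degree $n$ term of $B_n$. Cauchy's estimate with $\ep=1/(2Kn)$ gives $\|\Phi^{(n)}\|\le(2Kn)^n$ for large $n$. So the upper limit is finite.

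Suppose that it is zero. Then for every $a>0$ there is $C_a$ with $\|\Phi^{(j)}\|\le C_a(aj)^j$ for all $j$. Let
\[
n=\lfloor1/(8a\ep)\rfloor,\qquad\Phi=\sum_{j=2}^n\Phi^{(j)}.
\]
On the complex ball of radius $4\ep$,
\[
\|\Phi\|_m\le C_a\sum_{j\ge2}(4aj\ep)^22^{2-j}\le C_a'\ep^2 .
\]
By Cauchy's estimates, $\Phi-\Phi^{(2)}$ and its first two derivatives are small as well: summing from $j=3$ gives the bound $C_a'\ep^3$. So for small $\ep$, $\Phi$ satisfies \eqref{class} with $\alpha=1$ and a constant $M$ independent of $a$.

By \eqref{bil}, the defect of $\Phi$ is holomorphic and bounded by $1$ on the complex ball $\|z\|_{m+1}<2\ep$. It vanishes to order $n$ at the origin. By the Schwarz lemma it is at most $2^{-n}$ for $\|z\|_{m+1}<\ep$. For small $a$ this contradicts Theorem \ref{thm:main}(a). So the upper limit is positive.

Finally, the set of $z$ for which $\sum\ep^n\Phi^{(n)}(z)$ has a positive radius of convergence is the union of the closed sets
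\[
\{z\in\bE^m:\|\Phi^{(n)}(z)\|_m\le j^n\text{ for all }n\},\qquad j=1,2,\dots
\]
Suppose that one of them contains a closed ball with center $z_0$ and radius $r$. Apply the identity
\[
n!\,\Phi^{(n)}(z)=\sum_{l=0}^n(-1)^{n-l}\binom nl\Phi^{(n)}(z_0+lz)
\]
with $\|z\|_m=r/n$. It gives $\|\Phi^{(n)}\|\le C^n$, which we have just excluded. So each of these sets is nowhere dense, and Baire's theorem completes the proof.
\end{proof}

\end{document}
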